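\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\notion}[1]{\textbf{\textit{#1}}}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\bG}{\mathbf G}\newcommand{\bP}{\mathbf P}\newcommand{\bE}{\mathbf E}
\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CLE}{CLE}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\CR}{CR}\DeclareMathOperator{\capa}{cap}\DeclareMathOperator{\diam}{diam}

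\begin{document}
\title{Failure of quenched universality for the FK model\\ on random planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Holden and Sun conjectured that a model with a conformally invariant scaling limit on a regular lattice has the same limit, in the quenched sense, on conformally embedded random planar maps. We disprove this for the Fortuin--Kasteleyn (FK) model with any cluster weight $q\in(2,4]$. The result covers the infinite uniform, tree-weighted and FK-weighted maps, every edge weight, and every embedding under which the map and its exploration converge to Liouville quantum gravity. It holds even when the map is weighted by the same model: for $q\in(2,4)$, two conditionally independent FK configurations on the FK-weighted map do not converge to independent conformal loop ensembles. The proof also establishes the relevance of disorder predicted by the Harris criterion on $\Z^2$. For $q\in(2,4]$, arbitrarily weak i.i.d.\ bond disorder drives the quenched law out of a fixed neighborhood of $\CLE_\kappa$.
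\end{abstract}

\section{Introduction}

A lattice model on a random planar map has two layers of randomness, the map and the configuration. An \notion{annealed} scaling limit concerns their joint law, and a \notion{quenched} scaling limit concerns the conditional law of the configuration given the map. For critical loop models, the annealed limit is described by a Liouville quantum gravity (LQG) surface with an independent conformal loop ensemble (CLE). The independence suggests that the quenched limit is the same CLE. This does not follow formally, since the map contains microscopic information which the limiting surface has lost.

Holden and Sun proved the quenched statement for site percolation on uniform triangulations: conditionally independent percolations on one map converge to independent copies of $\CLE_6$ \cite[Theorem~1.6]{HS}. This is the main step in their proof of convergence under the Cardy embedding. In \cite[Section~1.5]{HS} they conjectured that every conformally invariant scaling limit on a regular lattice persists, in the quenched sense, on conformally embedded random maps. They also proposed to extend their theorem to a model on the map weighted by its own partition function, as a route to embeddings built from observables of that model.

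For the FK model with $1\le q\le4$, the premise of the conjecture was recently established: the critical loops on $\Z^2$ converge to $\CLE_\kappa$ \cite{OAa,ADHLM}. The annealed limit of FK-weighted maps of the sphere with $0<q<4$ was obtained in \cite{OAb}. In this paper we show that the conjecture is nevertheless false when $q>2$. This range includes the FK representation of the three-state Potts model.

\subsection{The FK model in an embedded random environment}

By a \notion{plane graph} we mean an infinite connected multigraph $G$ drawn in $\C$ together with its dual, such that the quadrilaterals having an edge and its dual edge as diagonals form a locally finite tiling of $\C$. Its \notion{mesh} is the supremum of their spherical diameters.

Fix $q\in(2,4]$ throughout, and let $v_e>0$ be edge weights. For a finite edge set $J$, let $\partial J$ be the set of vertices incident to both $J$ and its complement. A boundary condition is a partition $\xi$ of $\partial J$. It defines the probability measure
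\[
\phi_J^\xi(\omega)\propto q^{k(\omega,\xi)}\prod_{e\in J}v_e^{\omega_e},\qquad \omega\in\{0,1\}^J,
\]
where $k(\omega,\xi)$ counts the clusters after each class of $\xi$ has been contracted. An \notion{FK measure} on $G$ is a law $\phi$ such that, for every finite $J$, the conditional law of $\omega|_J$ given the other edges is a mixture of the $\phi^\xi_J$.

Let $\Gamma(\omega)$ be the collection of loops separating the open clusters from the dual clusters. We orient each loop so that the open cluster is on its right. Let $\bP$ be the law of whole-plane nested $\CLE_\kappa$, where
\[
\kappa=\frac{4\pi}{\arccos(-\sqrt q/2)}\in[4,16/3).
\]
Under $\bP$ the orientations alternate with the nesting, and a fair coin decides between the two possible choices. Two loop collections are within distance $\eps$ if there is a partial bijection between them such that unmatched loops have spherical diameter at most $2\eps$, and matched loops are within uniform spherical distance $\eps$ modulo orientation-preserving reparametrization. We write
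\[
d(\phi)=\text{the Prokhorov distance from $\bP$ to the law of $\Gamma(\omega)$ under $\phi$}.
\]

The environment has its own parameter $q_0\in[0,4)$. Let $M$ be the infinite FK-weighted planar map with cluster weight $q_0$ \cite{She,Chen}. For $q_0=0$ it is the tree-weighted map, and for $q_0=1$ it is the uniform map. It is encoded by an i.i.d.\ word $W=(W_i)_{i\in\Z}$, which also specifies an FK configuration with cluster weight $q_0$ on $M$, a subdivision of the surface of $M$ into triangles $(\mathsf T_i)_{i\in\Z}$, and a planar walk; see Section~\ref{sec:word}. The diffusive rescaling $Z_m$ of this walk at time scale $m$ converges to a correlated Brownian motion $Z$.

Define $\gamma\in[\sqrt2,2)$ by $q_0=2+2\cos(\pi\gamma^2/2)$. By the mating-of-trees theorem \cite{DMS}, $Z$ determines a space-filling $\mathrm{SLE}_{16/\gamma^2}$ curve $\eta:\R\to\C$, parametrized by the area of an independent $\gamma$-quantum cone, up to a complex affine map. We fix this map by requiring that $\eta(0)=0$, $\eta(1)>0$ and $\max_{[0,1]}|\eta|=1$.

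\begin{definition}\label{def:emb}
For $m\in\N$, let $\psi_m$ be an orientation-preserving homeomorphism from the surface of $M$ to $\C$, given by a measurable function of $W$. Let $\eta_m(t)$ be the image of the center of $\mathsf T_{\lfloor mt\rfloor}$. We call $(\psi_m)$ an \notion{LQG embedding} if the mesh of $\psi_m(M)$ tends to $0$ in probability and $(Z_m,\eta_m)$ converges in law to $(Z,f\circ\eta)$ for a random complex affine bijection $f$. Here $Z_m$ converges locally uniformly, and $\eta_m$ converges uniformly in the spherical metric. The embedding is \notion{normalized} if $f$ is the identity.
\end{definition}

Any LQG embedding can be normalized by a tight sequence of $W$-measurable affine maps. Since $\bP$ is affine invariant, this does not affect whether a quenched law converges to $\bP$.

\subsection{Main results}

Our main result is that no LQG embedding and no edge weight give quenched convergence to CLE.

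\begin{theorem}\label{thm:main}
Let $q\in(2,4]$, $q_0\in[0,4)$ and $v>0$. Let $\phi$ be an FK measure on $M$ with cluster weight $q$ and all edge weights equal to $v$, chosen measurably. Let $(\psi_m)$ be an LQG embedding, and let $\phi_m$ be $\phi$ viewed as a measure on the plane graph $\psi_m(M)$. Then $d(\phi_m)$ does not tend to $0$ in probability. More precisely, there is a $\delta_0>0$, depending only on $q$ and $q_0$, such that for normalized embeddings
\[
\limsup_{m\to\infty}\P[d(\phi_m)>\delta_0]\ge 1/20.
\]
\end{theorem}

The case $q_0=q$ shows that the FK analog of \cite[Theorem~1.6]{HS} fails already for two configurations.

\begin{corollary}\label{cor:two}
Let $q_0=q\in(2,4)$. Let $\omega_1$ be the FK configuration encoded by $W$, and let $\omega_2$ be a conditionally independent copy of it given $M$. There is no LQG embedding, depending only on $M$, under which $(\Gamma(\omega_1),\Gamma(\omega_2))$ converges in law to two independent copies of $\CLE_\kappa$.
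\end{corollary}

Thus, in any such embedding for which the annealed limit is CLE, the map retains information about the macroscopic loops. The same method applies to the random-bond model.

\begin{theorem}\label{thm:Z2}
For each $q\in(2,4]$ there is a $\delta_0>0$ with the following property. Let the edge weights on $\Z^2$ be i.i.d.\ with any law on $(0,\infty)$ other than a point mass. Let $\phi$ be an FK measure for these weights, chosen measurably, and let $\phi_m$ be $\phi$ viewed on $m^{-1}\Z^2$. Then $\limsup_{m}\P[d(\phi_m)>\delta_0]\ge1/20$.
\end{theorem}

Here $\delta_0$ does not depend on the law of the weights, which may be self-dual and arbitrarily concentrated near $\sqrt q$. In this sense $\CLE_\kappa$ is unstable under disorder.

\begin{remark}[Scope]
The theorems concern infinite-volume models with weights that do not depend on $m$. They exclude convergence, but not convergence along an arbitrarily sparse sequence of scales, and they do not identify the quenched limit. They do not contradict the convergence of the map itself to LQG. For theorems of that kind see \cite{Hol,HY} in the tree-weighted case and \cite{OAb} for FK-weighted spheres; we do not use them.
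\end{remark}

\subsection{Outline of the proof}

The relevant exponent is
\[
x=3\kappa/8-1,
\]
and the condition $q>2$ is equivalent to $x<1$. Heuristically, an edge of Euclidean size $\delta_e$ has covariance $\delta_e^{x}$ with a macroscopic event. Since $\sum_e\delta_e^2$ is of order one, the sum of the squared covariances should diverge when $x<1$. On the other hand, the map contains independent fair coins which decide whether certain edges are doubled. Bessel's inequality for these coins bounds the same sum.

The difficulty is that closeness to CLE gives no estimate for a single edge, and an arbitrary LQG embedding gives no control on $\delta_e$. We therefore follow a monotone perturbation of the boundary condition down to the lattice scale, a bounded number of scales at a time. There are three steps.

\begin{enumerate}
\item Inside a disk, such a perturbation is dominated by its effect on one bounded observable, the signed number of loops in a surrounding annulus (Lemma~\ref{lem:dom}).
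\item When $x<1$, spatial averages of these signed counts form a Cauchy family in $L^2(\bP)$, even if the small annuli are placed adversarially (Lemma~\ref{lem:sample}). With the first step, this shows that a class of perturbations is reproduced in most small disks. The sum of products of edge influences then at least doubles from one scale to the next (Proposition~\ref{prop:grow}).
\item On the map, we give each block of the word its own chart by resampling the rest of the word. This makes distant blocks independent. The locality of the mating of trees shows that the charts are conformally compatible (Section~\ref{sec:maps}).
\end{enumerate}

\subsection{Related works and outlook}

Harris \cite{Har} predicted when weak disorder changes a critical point. For the planar Potts model the threshold is $q=2$, and the new fixed point was studied perturbatively in \cite{Lud}. The resulting lack of self-averaging was predicted in \cite{AH}, and random lattices are discussed in \cite{JW}. The physics of measuring a critical configuration through noise \cite{NJ} is close in spirit to Corollary~\ref{cor:two}.

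Chayes, Chayes, Fisher and Spencer \cite{CCFS} proved a Harris-type inequality for a finite-size correlation length exponent. Proposition~\ref{prop:upper} is a variant of their argument. Their bound does not by itself constrain the scaling limit at the critical point. The role of the mixing rate in edge influences was discovered by Duminil-Copin and Manolescu \cite{DM}, from whom we borrow the word ``boost''. Their estimates use crossing bounds at all scales, which are not available here. Our one exact input is a formula of Liu, Wu and Zhuang \cite{LWZ}, who also suggested building the energy operator from odd and even loops. Random bonds in a near-critical window are studied in \cite{AM}.

The range $q>2$ in Theorem~\ref{thm:Z2} should be optimal. At $q=2$, quenched convergence of interfaces to $\mathrm{SLE}_{16/3}$ under weak two-valued disorder is proved in \cite{OAc}. We expect the analog of \cite[Theorem~1.6]{HS} to hold on FK-weighted maps for $1\le q\le2$. For $q_0=q>2$ we conjecture that the quenched limit is $\CLE_\kappa$ conditioned on the field in Remark~\ref{rmk:flip}.

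\subsection*{Structure of the paper}
Section~\ref{sec:pre} contains background. In Section~\ref{sec:ren} we state four deterministic inputs and deduce Theorem~\ref{thm:Z2}. In Section~\ref{sec:maps} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:two}. Section~\ref{sec:cle} contains the CLE estimates, and the four inputs are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}
We write $B(z,r)$ for the open Euclidean disk, $B_r=B(0,r)$, and $S=[-\frac12,\frac12]^2$. A \notion{step} is a number $s$ with $1/s\in\N$. The \notion{$s$-squares} are the $s^{-2}$ squares of side $s$ which tile $S$. For a plane graph and $U\subset\C$, let $E(U)$ be the set of edges whose quadrilateral meets $U$. We fix $\zeta>0$ with $(1+\zeta)x<1$.

Loops are drawn using fixed arcs in each quadrilateral. Two arcs cut off the dual corners if the edge is open, and two arcs cut off the primal corners if it is closed. An FK measure $\phi$ is \notion{$\delta$-conformal} if the mesh and $d(\phi)$ are both at most $\delta$.

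\subsection{Boosts}
We use the domain Markov property, the FKG inequality and the comparison between boundary conditions \cite[Chapters~3--4]{Gri}. Write $\xi\le\xi'$ if $\xi$ refines $\xi'$. The free and wired boundary conditions are denoted by $0$ and $1$. The limits of $\phi_J^0$ and $\phi^1_J$ as $J$ exhausts $G$ are the free and the \notion{wired measure}. Every FK measure lies stochastically between them.

\begin{definition}
A \notion{boost} on a finite edge set $J$ is a nonnegative linear combination of the signed measures $\phi_J^{\xi'}-\phi_J^\xi$ with $\xi\le\xi'$.
\end{definition}

A boost $\nu$ satisfies $\nu(\omega_e)\ge0$ for all $e\in J$. Its restriction to $J'\subset J$ is a boost on $J'$, since a monotone coupling of $\phi^\xi_J$ and $\phi_J^{\xi'}$ induces ordered boundary conditions on $J'$.

\subsection{Signed loop counts}\label{sec:Y}
Let $a\ge2$ be an integer. For a loop collection, let $\cL(z,r)$ be the set of loops which lie in $\{u:r<|u-z|<ar\}$ and have nonzero winding number around $z$. By scale invariance we may fix $a$ so that
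\begin{equation}\label{eq:a}
\bP[\#\cL(z,r)\ge2]>0.9 .
\end{equation}
Let $N^+_{z,r}$ and $N^-_{z,r}$ count the counterclockwise and the clockwise loops of $\cL(z,r)$. A counterclockwise FK loop has the open cluster on its outside. Set
\[
Y_{z,r}=N^+_{z,r}-N^-_{z,r},\qquad X_{z,r}=r^{-x}Y_{z,r}.
\]
The loops of $\cL(z,r)$ are consecutive in the nested sequence around $z$, so their orientations alternate. Hence $|Y_{z,r}|\le1$. By symmetry, $\bE[Y_{z,r}]=0$.

By scale invariance, $\bP$-a.s.\ no loop winding around $z$ has a prescribed minimal or maximal distance from $z$. Therefore the counts are jointly continuous in the loop collection, the center and the radii, at $\bP$-a.e.\ collection. Compactness then gives the following principle.

\begin{itemize}
\item[(C)] For a bounded function of finitely many such counts, the expectation under a $\delta$-conformal measure converges to the $\bP$-expectation as $\delta\to0$. The convergence is uniform when the centers and radii range over compact subsets of $\C$ and $(0,\infty)$.
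\end{itemize}

\subsection{Words and the mating of trees}\label{sec:word}
The letters of $W$ take the values $\mathsf h,\mathsf c,\mathsf H,\mathsf C,\mathsf F$ with probabilities $\frac14,\frac14,\frac{1-p}4,\frac{1-p}4,\frac p2$, where $p=\sqrt{q_0}/(2+\sqrt{q_0})$. The letters $\mathsf h$ and $\mathsf c$ are burgers. An order $\mathsf H$ or $\mathsf C$ is matched to the latest unmatched burger of its type, and an order $\mathsf F$ to the latest unmatched burger of either type. Almost surely every letter has a match.

The triangle $\mathsf T_i$ is glued to $\mathsf T_{i\pm1}$, and it forms a quadrilateral with the triangle of its match. The sequence of triangles crosses each side of each quadrilateral once, following the contour of a spanning tree of $M$. A letter $\mathsf h$ and its match are the two passages along a tree edge. A letter $\mathsf c$ and its match cross the two ends of a non-tree edge. The walk records the net numbers of burgers of the two types. See \cite[Sections~2 and~4]{She}. Call a finite interval of $\Z$ \notion{closed} if all its letters are matched inside it. We use the following facts.

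\begin{itemize}
\item[(M1)] The number of letters $\mathsf F$ in an interval of length $n$ whose match lies outside the interval is $o(\sqrt n)$ in probability \cite[Remark~3.17]{She}.
\item[(M2)] For fixed $t_0\in\R$ and $c>0$, the curve determined by $c^{-1/2}(Z(t_0+c\,\cdot)-Z(t_0))$ is a complex affine image of $\eta(t_0+c\,\cdot)$ \cite[Theorems~1.9 and~1.11]{DMS}.
\item[(M3)] If two copies of $Z$ agree on $[-T,T]$, their curves satisfy $\eta^2(t)=F(\eta^1(t))$ for a conformal map $F$ on the interior of $\eta^1([-T,T])$, whenever $|t|\le T$ and $\eta^1(t)$ lies in that interior \cite[Lemma~4.9]{GHS}.
\item[(M4)] An interval of length $n$ is closed with probability at most $n^{-1-4/\gamma^2+o(1)}$ \cite{GS}. For $q_0=0$ this is the classical $O(n^{-3})$ bound for excursions in a quadrant.
\end{itemize}

\section{A renormalization of edge influences}\label{sec:ren}

The four results stated in this section are proved in Section~\ref{sec:proofs}. Let $R=32a^3$. Let $s_0\le1/a$ be a small step, depending only on $q$, which is fixed in Section~\ref{sec:growproof}. Let $\cP$ consist of $(0,4)$ and the pairs $(z,s_0)$, where $z$ is the center of an $s_0$-square.

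\begin{definition}
The \notion{amplitude} of a boost $\nu$ on $E(B_R)$ is $A(\nu)=\nu(X_{0,4})$. The boost is \notion{flat} if $A(\nu)>0$ and $\nu(X_{z,r})\ge A(\nu)/2$ for all $(z,r)\in\cP$.

An \notion{environment} $\bG=(G,v,v',\cD)$ is a plane graph with two families of edge weights and a set $\cD$ of edges. It is $\delta$-conformal if both of its wired measures are. Its \notion{strength} is
\[
\str(\bG)=\inf_{\nu,\nu'}\ \frac{1}{A(\nu)A(\nu')}\sum_{e\in\cD\cap E(B_2)}\nu(\omega_e)\,\nu'(\omega_e)\in[0,\infty],
\]
where $\nu$ and $\nu'$ range over the flat boosts for $v$ and $v'$, respectively.
\end{definition}

The strength depends only on the quadrilaterals which meet $B_R$ and on their neighbors.

\begin{definition}
An \notion{$\eps$-copy} of an environment $\bG^\circ$ in $\bG$ is an orientation-preserving homeomorphism $\theta$ from $B_{2R}$ onto a subset of $\C$ with the following properties.
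\begin{itemize}
\item For some $w\in\C$ and $\lambda\neq0$, we have $|\theta(u)-w-\lambda u|\le\eps|\lambda|$ on $B_{2R}$.
\item The quadrilaterals of $\bG^\circ$ which meet $B_{2R}$ have Euclidean diameter at most $1$. Those contained in $B_{2R}$ are carried onto quadrilaterals of $\bG$, preserving edges, arcs, both weights, and membership in $\cD$.
\end{itemize}
We call $|\lambda|$ the scale of the copy, and we say that the copy lies in $Q$ if $\theta(B_{2R})\subset Q$.
\end{definition}

The key estimate is that the strength grows from one scale to the next.

\begin{proposition}\label{prop:grow}
There are $\eps,s_1\in(0,1)$ such that for every step $s\le s_1$ there is a $\delta_s>0$ with the following property. Let $t>0$ and let $\bG$ be $\delta_s$-conformal. Suppose that at least half of the $s$-squares contain an $\eps$-copy, of scale at least $s^{1+\zeta/2}$, of some environment of strength at least $t$. Then $\str(\bG)\ge2t$.
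\end{proposition}

In the next three statements, $\delta_*>0$ and $C$ depend only on $q$.

\begin{proposition}\label{prop:upper}
Let $G$ be a plane graph with weights $v^-\le v^+$, and suppose that $v^+_e\ge(1+\beta)v^-_e$ for all $e\in\cD$, where $\beta>0$. Let $\sigma,\sigma'$ be independent families of i.i.d.\ fair signs, let $v^\sigma_e=v_e^{\sigma_e}$, and let $\bG=(G,v^\sigma,v^{\sigma'},\cD)$. Then for $t>0$,
\[
\P[\bG\text{ is $\delta_*$-conformal and }\str(\bG)\ge t]\le C(1+1/\beta)^2/t .
\]
\end{proposition}

\begin{lemma}\label{lem:pos}
If the mesh is at most $\delta_*$ and some edge of $\cD\cap E(B_2)$ lies on a doubly infinite simple path, then $\str(\bG)>0$.
\end{lemma}

\begin{lemma}\label{lem:unique}
Suppose that an FK measure on a weighted graph is $\delta_*$-conformal in each of a sequence of drawings, and that every edge belongs to $E(B_2)$ in all but finitely many of them. Then the weighted graph has only one FK measure.
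\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:Z2}]
Fix a step $s\le s_1$ such that $s/(4R)\ge s^{1+\zeta/2}$ and such that a $\mathrm{Binomial}(s^{-2},2/3)$ variable exceeds $s^{-2}/2$ with probability at least $0.9$. Let $K=4R/s$ and $\delta_0=\min(\delta_s,\delta_*)$. Suppose that the conclusion fails. With positive probability, $\phi_m$ is then $\delta_0$-conformal for infinitely many $m$. By Lemma~\ref{lem:unique} and ergodicity, $\phi$ is a.s.\ the wired measure.

Let $v_e^-$ and $v_e^+$ be the minimum and maximum of two independent copies of the weight of $e$. Choose $\beta>0$ so that an edge belongs to $\cD=\{e:v^+_e\ge(1+\beta)v_e^-\}$ with positive probability. Both $v^\sigma$ and $v^{\sigma'}$ have the law of the original weights. Hence $\bG_m=(m^{-1}\Z^2,v^\sigma,v^{\sigma'},\cD)$ is $\delta_0$-conformal with probability at least $0.9$ for all large $m$.

The maps $u\mapsto w+u/K$, with $w$ the center of an $s$-square, are exact copies in $\bG_{Km}$ of translates of $\bG_m$. Their strengths are i.i.d. By Proposition~\ref{prop:grow}, for all large $m$ and all $t>0$,
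\[
\P[\str(\bG_m)\ge t]\ge2/3\quad\Longrightarrow\quad\P[\str(\bG_{Km})\ge2t]\ge0.8 .
\]
By Lemma~\ref{lem:pos}, the premise holds for a large $m_0$ and some $t>0$. So for every $k$, with probability at least $1/2$, the environment $\bG_{K^km_0}$ is $\delta_*$-conformal and has strength at least $2^kt$. This contradicts Proposition~\ref{prop:upper}, applied conditionally on $v^\pm$.
\end{proof}

\section{The FK model on random planar maps}\label{sec:maps}

In this section $(\psi_m)$ is a normalized LQG embedding.

\subsection{Independent disorder in the map}
A \notion{gadget} is an occurrence in $W$ of one of the subwords $\mathsf{chC}$ and $\mathsf{cCh}$. In both, $\mathsf c$ is matched with $\mathsf C$, and this pair encodes an auxiliary edge. In $\mathsf{chC}$ the auxiliary edge is parallel to the tree edge encoded by $\mathsf h$. In $\mathsf{cCh}$ it is a self-loop. Distinct gadgets do not overlap. Replacing one type by the other neither creates nor destroys a gadget, and the two types have the same probability.

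Let $\sigma=(\sigma_i)_{i\in\Z}$ and $\sigma'$ be independent sequences of fair signs, independent of $W$. Define $W^\sigma$ by rewriting a gadget which starts at $i$ as $\mathsf{chC}$ if $\sigma_i=+$, and as $\mathsf{cCh}$ otherwise. Then $W^\sigma$ has the law of $W$, and the two walks differ by a bounded amount.

The \notion{skeleton} $\overline M$ is obtained by deleting the auxiliary edges. It is the same for $W$ and $W^\sigma$. We draw it on the surface of $M$ by merging the quadrilateral of each auxiliary edge into that of its tree edge. Let $\cD$ be the set of tree edges of gadgets. Set $v^-_e=v$ and $v^+_e=(1+v)^2-1\ge 2v$ for $e\in\cD$, and $v_e^\pm=v$ otherwise. Declare a pair of parallel edges open when one of them is open. This carries the wired measure on the map of $W^\sigma$ to the wired measure on $(\overline M,v^\sigma)$, and it changes loops only within single quadrilaterals of $\overline M$. Define
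\[
\bG_m=(\psi_m(\overline M),v^\sigma,v^{\sigma'},\cD),
\]
where $\psi_m$ is computed from $W$. In particular, the drawing does not depend on $\sigma$ or $\sigma'$.

\begin{lemma}\label{lem:conf}
Let $\delta_0\le\delta_*$, and suppose that $\limsup_m\P[d(\phi_m)>\delta_0]<1/20$ in Theorem~\ref{thm:main}. Then $\bG_m$ is $2\delta_0$-conformal with probability at least $0.9$ for all large $m$.
\end{lemma}

\begin{proof}
Along a subsequence, a.s.\ each triangle is eventually mapped into $B_2$. With positive probability, $\phi_m$ is $\delta_0$-conformal for infinitely many $m$ in this subsequence. Uniqueness of the FK measure is invariant under shifts of $W$. By Lemma~\ref{lem:unique} and ergodicity, $\phi$ is a.s.\ the wired measure.

The rescaled walks of $W$ and $W^\sigma$ have the same limit $Z$, and $Z$ determines $\eta$. Hence the curves $\eta_m$ computed from $W$ and from $W^\sigma$ are at uniform spherical distance $o(1)$ in probability. So the two drawings of every quadrilateral of $\overline M$, and therefore of every loop, are uniformly close. The assumption applied to $W^\sigma$ and $W^{\sigma'}$ gives the lemma.
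\end{proof}

\begin{lemma}\label{lem:start}
We have $\P[\str(\bG_m)>0]\to1$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Call an index \emph{exposed} if it belongs to no closed interval. Since $4/\gamma^2>1$, (M4) shows that a.s.\ each index belongs to finitely many closed intervals. The union of two overlapping or adjacent closed intervals is closed. So exposed indices exist, and the gaps between them are closed intervals. If no $\mathsf h$ were exposed, neither would its match be, and the hamburger coordinate of the walk would be bounded below. This has probability zero. By stationarity, $W_0$ is an exposed $\mathsf h$ with positive probability.

Inserting $\mathsf c$ just before this letter and $\mathsf C$ just after it keeps it exposed, and multiplies probabilities by a constant. Hence gadgets with an exposed $\mathsf h$ have positive density. With probability tending to $1$ there is one in $[0,m/2]$, and its tree edge $e$ belongs to $E(B_2)$.

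By Lemma~\ref{lem:pos}, it remains to show that $e$ lies on a doubly infinite simple path. Otherwise, by Menger's theorem, $e$ belongs to a finite piece of $M$ attached to the rest at a single vertex. The face just outside this piece has two corners at that vertex. The two corresponding quadrilateral sides form a closed curve around $e$. The sequence of triangles crosses this curve exactly twice, so the triangles inside it form a closed interval. This contradicts the choice of $e$.
\end{proof}

\subsection{Local charts}
Let $\eps$ be as in Proposition~\ref{prop:grow}. By the Koebe distortion theorem there is an $R_1\ge4R$ such that every univalent $F:B_{R_1}\to\C$ satisfies
\begin{equation}\label{eq:koebe}
|F(u)-F(0)-F'(0)u|\le\tfrac\eps2|F'(0)|\qquad\text{for }|u|\le3R.
\end{equation}
Fix $T\in\N$ such that, with probability greater than $0.9$, we have $|\eta(t)|>R_1$ for all $|t|\ge T-1$. Say that $\bG_m$ is \notion{confined} if every triangle whose image meets $B_{R_1}$ has index $|i|\le(T-1)m$. This has probability at least $0.9$ for large $m$.

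For $j\in\Z$ we define new letters and signs. At each index $|i|\le Tm$, copy those of $(W,\sigma,\sigma')$ at $i+jm$. At all other indices sample them afresh, independently for different $j$. Let $\bG_m^j$ be constructed from the result in the same way as $\bG_m$. It has the law of $\bG_m$. The data for values of $j$ spaced at least $2T+1$ apart are independent.

\begin{lemma}\label{lem:chart}
Fix $K\in\N$. With probability tending to $1$ as $m\to\infty$, the following holds for every $|j|\le K^2$ such that $\bG^j_m$ is confined. There is an $\eps$-copy of $\bG_m^j$ in $\bG_{Km}$ whose scale is at least $\frac13\diam\eta_{Km}([\frac jK,\frac{j+1}K])$ and whose image lies in the triangles with indices within $Tm$ of $jm$.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence on which all the data converge jointly. By the Skorokhod representation theorem we may assume a.s.\ convergence. Let $(Z,\eta)$ be the limit for $\bG_{Km}$, and let $(Z^j,\eta^j)$ be the limit for $\bG^j_m$. By (M1),
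\[
Z^j(t)=\sqrt K\,\bigl(Z(\tfrac{j+t}K)-Z(\tfrac jK)\bigr)\qquad\text{for }|t|\le T .
\]
By (M2) and (M3) there is a conformal map $F_j$ on the interior of $\eta^j([-T,T])$ with $F_j(\eta^j(t))=\eta(\frac{j+t}K)$.

Suppose that $\bG_m^j$ is confined for infinitely many $m$, and consider only those $m$. Then $\eta^j(t)\notin B_{R_1}$ for $|t|>T-1$. So $F_j$ is defined on $B_{R_1}$ and satisfies \eqref{eq:koebe}. For large $m$, the triangles which meet $B_{3R}$, and their neighbors, have indices $|i|\le (T-1)m$. Whether two letters are matched depends only on the subword from one to the other. Therefore these triangles are glued in the same way as the triangles $\mathsf T_{i+jm}$ of $M$, and they carry the same gadgets and signs.

The identification of triangles thus defines a local homeomorphism $\theta$ on $B_{2R}$. It is injective because distinct triangles have distinct images. Since both meshes tend to $0$, we have $\theta\to F_j$ uniformly. Hence $\theta$ is eventually an $\eps$-copy with $\lambda=F_j'(0)$. Finally, $|\eta^j|\le1$ on $[0,1]$, so \eqref{eq:koebe} gives $\diam\eta([\frac jK,\frac{j+1}K])\le(2+\eps)|\lambda|$.
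\end{proof}

\subsection{Long runs of large cells}
Proposition~\ref{prop:grow} requires copies in a set of substantial Lebesgue measure. This set may carry very little quantum area. The next lemma provides enough candidates in it that a positive probability of success for each will suffice.

\begin{lemma}\label{lem:run}
There are $\chi,C'>0$ and integers $K=K(s)\le s^{-C'}$ such that, with probability tending to $1$ as $s\to0$, at least half of the $s$-squares $Q$ have the following property. There are $\lceil s^{-\chi}\rceil$ consecutive integers $j\in[-K^2,K^2]$ for which the cell $\eta([\frac jK,\frac{j+1}K])$ lies in the interior of $Q$ and has diameter greater than $3s^{1+\zeta/2}$.
\end{lemma}

\begin{proof}
Write $\eta=\lambda\tilde\eta$, where $\tilde\eta$ is the curve in the circle average embedding of the quantum cone and $\lambda\ne0$ is random. Let $\mu$ be the area measure in that embedding, and let $d_0=2+\gamma^2/2$. The field of the cone can be written as a whole-plane GFF $h$ plus a random function which is continuous off $0$. Indeed, the two fields have the same lateral part and continuous radial parts.

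The area measure of $h$ a.s.\ gives each disk of radius $u\le1$ centered in $B_1$ a mass between random constant multiples of $u^{\beta_1}$ and $u^{\beta_2}$, for deterministic $\beta_1,\beta_2>0$. This is a standard consequence of the moment bounds in \cite[Chapter~3]{BP}. Moreover, the law of $h(z+\rho\,\cdot)-h_\rho(z)$ does not depend on $z$ or $\rho$, and the circle average $h_\rho(z)$ is $o(\log\frac1\rho)$ in probability. So for fixed $z\neq0$ and $\chi>0$, the following hold with probability tending to $1$ as $\rho\to0$.
\begin{itemize}
\item[(a)] For all $w\in B(z,\rho)$ and $u\in(0,1]$, we have $\rho^{d_0+\chi}u^{\beta_1}\le\mu(B(w,u\rho))\le\rho^{d_0-\chi}u^{\beta_2}$.
\item[(b)] Some segment of $\tilde\eta$ contained in $B(z,\rho)$ covers a disk of radius $\rho^{1+\chi}$.
\end{itemize}
For (b) we used that segments of $\tilde\eta$ have nonempty interior, and that its law modulo parametrization is invariant under translation and scaling.

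Set $\rho=s^{1+\chi}$ and $K=\lceil\rho^{-d_0-(2+\beta_1)\chi}\rceil$, and suppose that $z$ satisfies (a) and (b). The segment in (b) has duration at least $\rho^{d_0+(1+\beta_1)\chi}\ge\rho^{-\chi}/K$. So it contains $\lceil s^{-\chi}\rceil$ consecutive cells when $s$ is small. Each cell has mass $1/K$. By the upper bound in (a), its diameter is at least a constant times $\rho^{1+(3+\beta_1)\chi/\beta_2}$. Choose $\chi$ so small that
\[
(1+\chi)\bigl(1+(3+\beta_1)\chi/\beta_2\bigr)<1+\zeta/2 .
\]

By Fubini's theorem, the set of points of any fixed disk which violate (a) or (b) has area tending to $0$ in probability. The variable $\lambda$ does not depend on $s$. So with probability tending to $1$, at least half of the $s$-squares contain in their central ninth a point $\lambda z$ with $z$ satisfying (a) and (b). Since $\rho=o(s)$, the corresponding cells of $\eta$ lie inside these squares. Their indices lie in $[-K^2,K^2]$ because $\eta^{-1}(S)$ is bounded.
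\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:two}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that the embedding is normalized. Fix a step $s\le s_1$ such that the event in Lemma~\ref{lem:run} has probability greater than $0.95$ and
\begin{equation}\label{eq:union}
(2K^2+1)\,2^{\,2-s^{-\chi}/(2T+1)}\le0.05 .
\end{equation}
Let $\delta_0=\frac12\min(\delta_s,\delta_*)$, which depends only on $q$ and $q_0$. Suppose that the conclusion fails, so that Lemma~\ref{lem:conf} applies. Let $\mathcal F_m(t)$ be the event that $\bG_m$ is confined and has strength at least $t$. We claim that there is an $m_0$ such that for all $m\ge m_0$ and all $t>0$,
\begin{equation}\label{eq:ind}
\P[\mathcal F_m(t)]\ge1/2\quad\Longrightarrow\quad\P[\mathcal F_{Km}(2t)]\ge1/2 .
\end{equation}

Assume the premise, and call $j$ \emph{good} if $\mathcal F_m(t)$ occurs for $\bG^j_m$. Consider a run of $\lceil s^{-\chi}\rceil$ consecutive integers. It contains at least $s^{-\chi}/(2T+1)-2$ integers which are spaced $2T+1$ apart and are at distance at least $T+1$ from its ends. These are good independently. By \eqref{eq:union}, outside an event of probability $0.05$, every such run in $[-K^2,K^2]$ contains a good integer at distance at least $T+1$ from its ends.

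The event in Lemma~\ref{lem:run} is open for uniform convergence. So for large $m$, outside an event of probability $0.05$, it holds for $\eta_{Km}$, with all the triangles of the relevant cells inside their squares. The environment $\bG_{Km}$ fails to be $\delta_s$-conformal with probability at most $0.1$, and fails to be confined with probability at most $0.1$. The conclusion of Lemma~\ref{lem:chart} fails with probability $o(1)$. None of the events in this paragraph involves $t$.

Outside these exceptional events, at least half of the $s$-squares contain an $\eps$-copy, of scale at least $s^{1+\zeta/2}$, of some $\bG_m^j$ with $j$ good. Proposition~\ref{prop:grow} then gives $\mathcal F_{Km}(2t)$. This proves \eqref{eq:ind}.

By Lemma~\ref{lem:start}, after increasing $m_0$ there is a $t>0$ with $\P[\mathcal F_{m_0}(t)]\ge1/2$. So for every $k$, with probability at least $0.4$, the environment $\bG_{K^km_0}$ is $\delta_*$-conformal and has strength at least $2^kt$. This contradicts Proposition~\ref{prop:upper}, applied conditionally on $W$ with $\beta=1$.
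\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
The pair $(M,\omega_1)$ is the local limit of finite FK-decorated maps \cite{She,Chen}. In a finite map, the conditional law on an edge set $J$, given the map and the other edges, is some $\phi_J^\xi$ with $v=\sqrt q$. The mixtures of these measures form a closed convex set. Condition on a large ball around the root, pass to the local limit, and then use martingale convergence. This shows that the conditional law $\phi$ of $\omega_1$ given $M$ is an FK measure.

Suppose that the two embedded loop collections converge to independent copies of $\CLE_\kappa$. For every bounded continuous $f$ with $\bE f=0$,
\[
\E\bigl[\phi_m(f(\Gamma))^2\bigr]=\E\bigl[f(\Gamma(\omega_1))f(\Gamma(\omega_2))\bigr]\to0 .
\]
Applying this to a countable convergence-determining family gives $d(\phi_m)\to0$ in probability. This contradicts Theorem~\ref{thm:main}.
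\end{proof}

\section{Signed loop counts of CLE}\label{sec:cle}

Whole-plane CLE, without orientations, is M\"obius invariant (\cite{GMQ} for $\kappa>4$ and \cite{KW} for $\kappa=4$). If one explores the loops around a point from the outside, then given the current loop, the loops in the complementary component containing the point form a nested CLE in that component; see \cite[Section~2.3]{GMQ} and \cite{KW}. In a domain, the $k$th outermost loop winding around a point is said to have \emph{level} $k$.

\begin{theorem}[{\cite[Theorem~1.5]{LWZ}}]\label{thm:LWZ}
Consider a nested $\CLE_\kappa$ in a simply connected domain $D\ni z$. Let $\mathsf m^{\rm odd}$ and $\mathsf m^{\rm even}$ be the intensity measures of the loops of odd and of even level which wind around $z$ and do not touch $\partial D$. Suppose that the ring between $\partial D$ and a loop $\ell$ is conformally equivalent to $\{\rho<|u|<1\}$. Then $\frac{d\mathsf m^{\rm odd}}{d\mathsf m^{\rm even}}(\ell)$ depends only on $\rho$, and as $\rho\to0$ it equals
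\[
1+4\cos\bigl(\tfrac{\kappa-4}4\pi\bigr)\rho^{x}+O(\rho^{2x}).
\]
\end{theorem}

\begin{proposition}\label{prop:two}
There are constants $b,b'>0$ such that
\begin{align}
|z-w|^{2x}\,\bE[X_{z,r}X_{w,r'}]&\to b&&\text{as }(r+r')/|z-w|\to0,\label{eq:two}\\
L^{x}\,\bE[-Y_{0,L}X_{z,r}]&\to b'&&\text{as $L\to\infty$, for fixed $z$ and $r$.}\label{eq:far}
\end{align}
\end{proposition}

\begin{proof}
Write $\capa$ for logarithmic capacity and $\CR$ for conformal radius. Let $U_{z,r}=\sum_{\ell\in\cL(z,r)}\capa(\ell)^x$. The loops of $\cL(z,r)$ have conformal radii about $z$ in $[r,ar]$. The logarithms of the conformal radii of successive loops have i.i.d.\ negative increments \cite{SSW}. So $\#\cL(z,r)$ has bounded moments, uniformly over domains. In particular $\bE[U_{z,r}]=u_0r^x$ with $u_0\in(0,\infty)$.

Let $\bE_D$ refer to nested CLE in a simply connected subdomain $D$ of the sphere, and let $r/\operatorname{dist}(z,\partial D)\to0$. Rescale around $z$ by $1/r$. A M\"obius map which tends to the identity sends a point of $\partial D$ to $\infty$, and the resulting domains exhaust $\C$. The CLE in these domains converges locally to whole-plane CLE \cite[Appendix~A]{MWW}. By uniform integrability, $\bE_D[U_{z,r}]=(u_0+o(1))r^x$. By the Koebe distortion theorem, the parameter $\rho$ of a loop $\ell\in\cL(z,r)$ is $(1+o(1))\capa(\ell)/\CR(D,z)$. With $c=2\cos(\frac{\kappa-4}4\pi)>0$, Theorem~\ref{thm:LWZ} gives
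\begin{equation}\label{eq:one}
\bE_D\Bigl[\sum_{\ell\in\cL(z,r)}(-1)^{\mathrm{level}(\ell)-1}\Bigr]=(c+o(1))\frac{\bE_D[U_{z,r}]}{\CR(D,z)^x}=(cu_0+o(1))\Bigl(\frac r{\CR(D,z)}\Bigr)^x .
\end{equation}

For \eqref{eq:two}, let $\ell'\in\cL(w,r')$, and let $D$ be the component of its complement in the sphere which contains $z$. Sending $w$ to $\infty$, we see that given $\ell'$ the loops in $D$ form a nested CLE. A loop $\ell\in\cL(z,r)$ has the same orientation as $\ell'$ exactly when an even number of loops separate them, that is, when its level in $D$ is odd. Moreover, $\CR(D,z)=(1+o(1))|z-w|^2/\capa(\ell')$. Summing \eqref{eq:one} over $\ell'$ gives
\[
\bE[Y_{z,r}Y_{w,r'}]=(cu_0+o(1))\,r^x|z-w|^{-2x}\,\bE[U_{w,r'}].
\]
This is \eqref{eq:two} with $b=cu_0^2$.

For \eqref{eq:far}, let $\ell'\in\cL(0,L)$, and let $D$ be the complementary component containing $0$. A loop of $\cL(z,r)$ has the orientation opposite to $\ell'$ exactly when its level in $D$ is odd. Also $\CR(D,z)=(1+o(1))\CR(D,0)$. By \eqref{eq:one} and scaling, \eqref{eq:far} holds with $b'=cu_0\,\bE\sum_{\ell'\in\cL(0,1)}\CR(D,0)^{-x}$.
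\end{proof}

A \notion{sampling} $\pi$ of step $s$ assigns to each $s$-square $Q$ a point $z\in Q$ and a radius $r\in[s^{1+\zeta},s]$. For $u\in Q$ we set $X_\pi(u)=X_{z,r}$. For $g\in L^2(S)$ we set $X_\pi[g]=\int_Sg(u)X_\pi(u)\,du$.

\begin{lemma}\label{lem:sample}
There is a positive nondecreasing function $\Delta$, with $\Delta(s)\to0$ as $s\to0$, such that for all samplings $\pi,\pi'$ of steps at most $s$ and all $g\in L^2(S)$,
\[
\bE\bigl[(X_\pi[g]-X_{\pi'}[g])^2\bigr]^{1/2}\le\Delta(s)\|g\|_2 .
\]
\end{lemma}

\begin{proof}
Let $I(g)=b\iint g(u)g(u')|u-u'|^{-2x}\,du\,du'$. It suffices to show that $\bE[X_\pi[g]X_{\pi'}[g]]\to I(g)$ as both steps tend to $0$, uniformly over the samplings and over $\|g\|_2\le1$.

Let $\pi$ have step $s$. By \eqref{eq:two}, $|\bE[X_\pi(u)X_\pi(u')]|$ is at most $C|u-u'|^{-2x}$ when $|u-u'|\ge Cs$. Since $|Y|\le1$, it is always at most $s^{-2(1+\zeta)x}$. Put $\alpha=2-2(1+\zeta)x>0$. By the Schur test, if $g$ is supported in a square of side $h\in[s,1]$, then
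\[
\bE\bigl[X_\pi[g]^2\bigr]\le Ch^{\alpha}\|g\|_2^2 .
\]

Now fix a step $h$, let both samplings have smaller steps, and split $g$ into its restrictions to the $h$-squares. By the Cauchy--Schwarz inequality, the pairs of equal or touching squares contribute $O(h^\alpha)$ to $\bE[X_\pi[g]X_{\pi'}[g]]$. They also contribute $O(h^\alpha)$ to $I(g)$. On the remaining pairs $|u-u'|\ge h$, and \eqref{eq:two} shows that $\bE[X_\pi(u)X_{\pi'}(u')]\to b|u-u'|^{-2x}$ uniformly. Let the two steps tend to $0$, and then let $h\to0$.
\end{proof}

\begin{remark}[Pivotal flips]\label{rmk:flip}
The $L^2$ limit of $X_\pi[g]$ is the energy field tested against $g$. It has variance $I(g)>0$ for $g\ne0$, and it is determined by arbitrarily small loops. It is therefore conserved by any finite sequence of flips at pivotal points. This is the obstruction, when $q>2$, to the ergodicity on which the dynamical argument of \cite{HS} rests.
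\end{remark}

\section{Propagation of boosts}\label{sec:proofs}

\subsection{Domination by a signed loop count}
Given an FK measure $\phi$, call $(z,r)$ \notion{regular} if the quadrilaterals which meet $B(z,8a^3r)$ have Euclidean diameter at most $r/100$ and
\[
\phi\bigl[\text{each of $\cL(z,r)$, $\cL(z,2ar)$, $\cL(z,4a^2r)$ has at least two loops}\bigr]\ge1/2 .
\]
By \eqref{eq:a} and (C), all $(z,r)$ in a given compact set are regular if $\phi$ is $\delta$-conformal and $\delta$ is small.

\begin{lemma}\label{lem:dom}
Let $(z,r)$ be regular, and let $\nu$ be a boost on $J\supset E(B(z,8a^3r))$. For every function $f$ of the edges in $E(B(z,r/2))$,
\[
|\nu(f)|\le32\,\nu(Y_{z,r})\,\phi(|f|).
\]
\end{lemma}

\begin{proof}
By linearity we may assume that $\nu=\phi^{\xi'}_J-\phi_J^\xi$ with $\xi\le\xi'$. Write $\mu=\phi^\xi_J$ and $H=d\phi_J^{\xi'}/d\mu$. The function $H$ is increasing, and it depends only on which vertices of $\partial J$ are connected by $\omega$.

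For $\Lambda\subset J$, let $H_\Lambda^+$ and $H^-_\Lambda$ be the $\mu$-expectations of $H$ given that $\Lambda$ is entirely open and entirely closed, respectively. By the FKG inequality, $H^-_\Lambda\le\mu[H\mid\omega|_\Lambda]\le H_\Lambda^+$. Moreover, $H^+_\Lambda\ge1$ increases with $\Lambda$ and $H_\Lambda^-\le1$ decreases with $\Lambda$. Say that an event determined by $\omega|_\Lambda$ \emph{wires} $\Lambda$ if on it the open edges of $\Lambda$ connect all of $\partial\Lambda$, and that it \emph{frees} $\Lambda$ if they connect no two vertices of $\partial\Lambda$. By the domain Markov property, the expectation of $H$ given such an event is $H_\Lambda^+$ or $H^-_\Lambda$, respectively.

\smallskip\noindent\textbf{Step 1. Comparison of boundary conditions.} Let $O$ and $O^*$ be the events that there is an open circuit, respectively a dual circuit, around $z$ in $\{\frac32ar<|u-z|<3a^2r\}$. A loop is bordered by circuits of both kinds. So with $\phi$-probability at least $1/2$, the event $O$ occurs and there is a dual circuit around $z$ in $\{\frac72a^2r<|u-z|<5a^3r\}$. Inside the outermost such dual circuit the measure is free, and it is dominated by every $\phi_J^\xi$. The same argument applies with the two kinds of circuits exchanged. Hence
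\begin{equation}\label{eq:rsw}
\phi_J^\xi(O)\ge1/2\quad\text{and}\quad\phi^\xi_J(O^*)\ge1/2\qquad\text{for every }\xi .
\end{equation}
Let $I_1=E(B(z,ar))$. Decomposing according to the innermost circuit, $O$ is a disjoint union of events which wire sets containing $I_1$. Likewise $O^*$ is a disjoint union of events which free such sets. Therefore
\[
H^+_{I_1}\le\mu[H\mid O]=\frac{\phi_J^{\xi'}(O)}{\mu(O)}\le2,\qquad H^-_{I_1}\ge\mu[H\mid O^*]=\frac{\phi_J^{\xi'}(O^*)}{\mu(O^*)}\ge\frac12 .
\]
This holds for every ordered pair of boundary conditions, in particular with the free one as the smaller. So the marginals on $I_1$ of all the $\phi^\xi_J$, and of their mixture $\phi$, are within a factor $4$ of each other. Two consecutive loops have opposite orientations, so $\phi(N^\pm_{z,r})\ge1/2$. It follows that $\mu(N^\pm_{z,r})\ge1/8$.

\smallskip\noindent\textbf{Step 2. Conditioning on a loop.} Let $I=E(B(z,r/2))$. For a possible loop $\ell$ of $\cL(z,r)$, let $\Lambda_\ell\supset I$ be the set of edges whose quadrilateral is visited or surrounded by $\ell$. The vertices of $\partial\Lambda_\ell$ lie outside $\ell$. If $\ell$ is counterclockwise, they lie on the open path bordering $\ell$, so $\{\ell\in\Gamma\}$ wires $\Lambda_\ell$. If $\ell$ is clockwise, every open edge of $\Lambda_\ell$ has both endpoints inside $\ell$, so $\{\ell\in\Gamma\}$ frees $\Lambda_\ell$. Summing over $\ell$,
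\[
\nu(Y_{z,r})=\mu\bigl[(H-1)(N^+_{z,r}-N^-_{z,r})\bigr]\ge(H_I^+-1)\mu(N^+_{z,r})+(1-H_I^-)\mu(N^-_{z,r})\ge\tfrac18(H_I^+-H_I^-).
\]
On the other hand, $|\nu(f)|=|\mu[(H-1)f]|\le(H_I^+-H_I^-)\,\mu(|f|)$, and $\mu(|f|)\le4\phi(|f|)$ by Step~1.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unique}]
Take $\delta_*$ so small that $(0,4)$ is regular. Pass to a subsequence of drawings in which $E(B_R)$ for each drawing is contained in $E(B_2)$ for the next. By \eqref{eq:rsw}, under the wired measure each drawing has a dual circuit around $E(B_2)$ with conditional probability at least $1/2$, given the edges outside its set $E(B_R)$. So a.s.\ every finite set is surrounded by a dual circuit. Conditioning on the outermost such circuit in a large region shows that the wired measure is dominated by the free one. Hence all FK measures coincide.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:grow}}\label{sec:growproof}
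We now fix the step $s_0\le1/a$ so that $256\,\Delta(s_0)\le1/40$. Let $\phi$ be the wired measure for $v$, and let $\nu$ be a flat boost for $v$ with amplitude $A$. We will show that $\nu$ restricts to a flat boost in most of the copies.

\smallskip\noindent\textbf{Step 1. Comparison of samplings.} For a sampling $\pi$, let $p_\pi(u)=\nu(X_\pi(u))$. Let $\pi$ have step $s\le s_0$ and let $\pi'$ have step $s'\in\{s,s_0\}$. By (C), if $\delta_s$ is small, the bound of Lemma~\ref{lem:sample} holds under $\phi$ for all such pairs, with $2\Delta(s')$ as the constant. The variable $X_\pi[g]-X_{\pi'}[g]$ depends only on $E(B_2)$, and $\nu(Y_{0,4})=4^xA\le4A$. Apply Lemma~\ref{lem:dom} at $(0,4)$ and take the supremum over $\|g\|_2\le1$. This gives
\begin{equation}\label{eq:profile}
\|p_\pi-p_{\pi'}\|_{L^2(S)}\le256\,\Delta(s')\,A .
\end{equation}

Choose one copy in each $s$-square which has one as in the proposition, with parameters $(w,\lambda)$. By a degree argument its image contains $B(w,R|\lambda|)$, so this disk lies in the square. Define $\pi_*$ by assigning $(w,16a|\lambda|)$ to the square. For $(z,r)\in\cP$, define $\pi_{z,r}$ by assigning $(w+\lambda z,|\lambda|r)$. To the other squares assign their centers and the radius $s$. These are samplings of step $s$ as soon as $s^{\zeta/2}\le s_0$.

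Let $\pi_0$ be the sampling of step $s_0$ by centers, with radius $s_0$. Flatness gives $p_{\pi_0}\ge A/2$, and \eqref{eq:profile} gives $\|p_{\pi_*}-p_{\pi_0}\|_2\le A/40$. So $p_{\pi_*}\ge A/4$ outside a set of area $1/100$. Take $s_1$ so small that $\#\cP\cdot(400\cdot256\,\Delta(s_1))^2\le1/100$. By \eqref{eq:profile} again, outside another set of area $1/100$ we have $|p_{\pi_{z,r}}-p_{\pi_*}|\le A/400$ for all $(z,r)\in\cP$. Hence on all but a proportion $2/100$ of the $s$-squares, the value $P$ of $p_{\pi_*}$ satisfies
\begin{equation}\label{eq:goodsq}
P\ge A/4\qquad\text{and}\qquad|p_{\pi_{z,r}}-P|\le P/100\quad\text{for all }(z,r)\in\cP .
\end{equation}

\smallskip\noindent\textbf{Step 2. Change of chart.} Consider a square which has a copy and satisfies \eqref{eq:goodsq}. Let $Y^\circ_{z,r}$ and $X^\circ_{z,r}$ be the counts computed in the drawing of the copied environment, transported by $\theta$. For $\eps<s_0/2$, we have $Y^\circ_{z,r}=Y_{w+\lambda z,|\lambda|r}$ unless some loop winding around $w+\lambda z$ lies in the annulus with radii $(r-\eps)|\lambda|$ and $(ar+\eps)|\lambda|$ but not in the one with radii $(r+\eps)|\lambda|$ and $(ar-\eps)|\lambda|$.

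By scale invariance, the $\bP$-probability of this event is less than a number $\alpha(\eps)$ which does not depend on $w$, $\lambda$ or $s$, and which tends to $0$ with $\eps$. By (C), its $\phi$-probability is at most $2\alpha(\eps)$ if $\delta_s$ is small. Both counts depend only on $E(B(w,8a|\lambda|))$. Lemma~\ref{lem:dom} at $(w,16a|\lambda|)$ therefore gives
\[
\bigl|\nu(X^\circ_{z,r})-|\lambda|^xp_{\pi_{z,r}}\bigr|\le r^{-x}\cdot32\,(16a|\lambda|)^xP\cdot4\alpha(\eps).
\]
Fix $\eps$, in terms of $a$ and $s_0$ only, so that the right side is at most $|\lambda|^xP/100$. With \eqref{eq:goodsq}, we get
\[
0.98\,|\lambda|^xP\le\nu(X^\circ_{z,r})\le1.02\,|\lambda|^xP\qquad\text{for all }(z,r)\in\cP .
\]
So the restriction of $\nu$ to the copy is a flat boost of the copied environment, with amplitude at least $s^{(1+\zeta)x}A/5$.

\smallskip\noindent\textbf{Step 3. Summation.} The same holds for a flat boost $\nu'$ for $v'$, with amplitude $A'$. So at least $0.46\,s^{-2}$ squares contain a copy on which both restrictions are flat with these amplitudes. The copies have disjoint edge sets, contained in $E(B_2)$, and all the terms $\nu(\omega_e)\nu'(\omega_e)$ are nonnegative. By the definition of strength,
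\[
\sum_{e\in\cD\cap E(B_2)}\nu(\omega_e)\nu'(\omega_e)\ \ge\ \frac{0.46}{25}\,s^{2(1+\zeta)x-2}\;t\,AA' .
\]
The exponent of $s$ is negative. After decreasing $s_1$, the right side is at least $2tAA'$. \qed

\subsection{Proof of Proposition~\ref{prop:upper} and Lemma~\ref{lem:pos}}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By \eqref{eq:far}, fix $L\ge2R$ such that $L^x\bE[-Y_{0,L}X_{z,r}]\in(0.9b',1.1b')$ for all $(z,r)\in\cP$. We may assume that the mesh is at most $\delta_*$. Let $\phi^\sigma$ be the wired measure for $v^\sigma$. For functions $f$ of $E(B_R)$, define
\[
\nu^\sigma(f)=\Cov_{\phi^\sigma}(-Y_{0,L},f)=\sum_{\ell}\pm\,\phi^\sigma(\ell\in\Gamma)\bigl(\phi^\sigma[f\mid\ell\in\Gamma]-\phi^\sigma[f]\bigr).
\]
The sum is over the possible loops of $\cL(0,L)$, and the sign is $+$ for clockwise loops. Given $\ell\in\Gamma$, the edges whose quadrilaterals are surrounded but not visited by $\ell$ have wired boundary conditions if $\ell$ is clockwise, and free ones otherwise. They include $E(B_R)$. So each term is a boost, and $\nu^\sigma$ is a boost for every $\sigma$. By (C), if $\delta_*$ is small and $\phi^\sigma$ is $\delta_*$-conformal, then $\nu^\sigma$ is flat with amplitude at least $b'L^{-x}/2$.

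Let $F(\sigma)=\phi^\sigma(-Y_{0,L})\in[-1,1]$. Fix $e\in\cD\cap E(B_2)$ and the signs at the other edges. Let $F^\pm$ and $p^\pm$ be the values of $F$ and $\phi^\sigma(\omega_e)$ for $\sigma_e=\pm$. The conditional laws given $\omega_e$ do not depend on $\sigma_e$. So neither does
\[
D_e=\phi^\sigma[-Y_{0,L}\mid\omega_e=1]-\phi^\sigma[-Y_{0,L}\mid\omega_e=0],
\]
and $\nu^\sigma(\omega_e)=p^{\sigma_e}(1-p^{\sigma_e})D_e$. In particular $D_e\ge0$. The odds of $p^+$ and $p^-$ have ratio $v_e^+/v_e^-\ge1+\beta$. Hence, for either value of $\sigma_e$,
\[
F^+-F^-=(p^+-p^-)D_e\ge\frac{\beta}{1+\beta}\,p^+(1-p^-)D_e\ge\frac\beta{1+\beta}\,\nu^\sigma(\omega_e).
\]
Thus $0\le\E[\nu^\sigma(\omega_e)]\le2(1+1/\beta)\,\E[\sigma_eF]$. The signs are orthonormal and $\sigma'$ is independent of $\sigma$. Bessel's inequality gives
\[
\E\sum_{e\in\cD\cap E(B_2)}\nu^\sigma(\omega_e)\nu^{\sigma'}(\omega_e)=\sum_{e\in\cD\cap E(B_2)}\E[\nu^\sigma(\omega_e)]^2\le4(1+1/\beta)^2 .
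\]
On the event in the proposition, the sum on the left is at least $t\,(b'L^{-x}/2)^2$. We conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
Let $e$ be the edge in the statement and let $J=E(B_R)$. It suffices to find, for each of the two families of weights, a $c>0$ such that $\nu(\omega_e)\ge cA(\nu)$ for all boosts $\nu$ on $J$. By telescoping, boosts are generated by the finitely many differences $\nu=\phi^{\xi'}_J-\phi^\xi_J$ in which $\xi'$ merges two classes of $\xi$. So it suffices to show that $A(\nu)>0$ implies $\nu(\omega_e)>0$ for such a difference.

Contract the classes of $\xi$, and join the two classes in question by an extra edge $e_0$ of weight $1$. Let $\hat\phi$ be the FK measure on this finite graph. Then $\nu=\hat\phi[\,\cdot\mid\omega_{e_0}=1]-\hat\phi[\,\cdot\mid\omega_{e_0}=0]$. The measure $\hat\phi$ is a product over the $2$-connected blocks. So if $A(\nu)>0$, there is a simple cycle through $e_0$ and an edge of $E(B_{4a})$.

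Since the mesh is small, $G$ has a simple circuit in $B_{6a}$ which surrounds $B_{5a}$. The cycle meets this circuit in at least two vertices, so the circuit belongs to the block of $e_0$. The doubly infinite path through $e$ contains a simple path through $e$ joining two distinct vertices of the circuit. Hence $e$ belongs to the same block, and some simple cycle contains both $e$ and $e_0$.

By the FKG inequality, $\Cov_{\hat\phi}(\omega_e,\omega_{e_0})$ is at least the average of their conditional covariances given the other edges, and these are all nonnegative. When the other open edges are exactly the remaining edges of that cycle, the conditional odds ratio of $(\omega_e,\omega_{e_0})$ equals $q>1$. So the covariance is positive, and $\nu(\omega_e)>0$.
\end{proof}

\end{document}
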